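\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{exmp}[subsubsection]{Example}

\newcommand{\sss}{\subsubsection{}}
\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\chG}{\check{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
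\newcommand{\sC}{\mathbf{C}}
\newcommand{\sH}{\mathbf{H}}
\newcommand{\sM}{\mathbf{M}}
\newcommand{\sK}{\mathbf{K}}
\newcommand{\sW}{\mathbf{W}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\Dmod}{\on{D-mod}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\IndCoh}{\on{IndCoh}}
\newcommand{\IC}{\on{IC}}
\newcommand{\Wh}{\on{Wh}}
\newcommand{\WF}{\on{WF}}
\newcommand{\SSu}{\on{SS}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\Fl}{\on{Fl}}
\newcommand{\bs}{\backslash}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\begin{document}

\title{Generalized Whittaker models and singular support in local geometric Langlands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex semisimple group of adjoint type. Local geometric Langlands filters each Iwahori-generated categorical representation of the loop group of $G$ by singular support, with steps indexed by the nilpotent orbits of the dual group. We describe every step automorphically. For any nilpotent element $f$ of the loop Lie algebra, the generalized Whittaker objects attached to $f$ generate exactly the step indexed by the Sommers dual of $f$. We deduce the wave front set of every such representation from its Langlands parameter, and prove a geometric M{\oe}glin--Waldspurger theorem for automorphic sheaves with Iwahori level.
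\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\sss Bezrukavnikov's equivalence \cite{Be16}, in the form established by Chen and Dhillon \cite{CD}, is the local geometric Langlands correspondence over the tame unipotent locus. It identifies categorical representations of a loop group generated by Iwahori invariants with ind-coherent sheaves of categories on the formal neighborhood of the dual nilpotent cone.

The objects on the spectral side have a singular support, which consists of nilpotent codirections and plays the role of Arthur's $SL_2$. The zero section gives the tempered representations. Chen and Dhillon show that these are governed by the Whittaker model, whose endomorphisms are the quasi-coherent sheaves on the completed nilpotent cone. Their partial Whittaker categories similarly account for the Richardson orbits.

\sss The goal of this paper is to find the automorphic meaning of an arbitrary singular support condition. For $p$-adic groups, one expects the Arthur $SL_2$ of a representation to bound its generalized Whittaker models, by conjectures of Jiang \cite{Ji} and of Hazeltine--Liu--Lo--Shahidi \cite{HLLS}. We show that in the geometric theory the relation is exact: the generalized Whittaker models and the singular support filtration determine the same subrepresentations.

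\subsection{Statement of results}

\sss Let $G$ be a complex semisimple group of adjoint type, with dual group $\chG$. Put $F=\bC(\!(t)\!)$. Let $G_F$ be the loop group, $I$ an Iwahori subgroup with pro-unipotent radical $I^+$, and $\Fl=G_F/I$.

A \emph{representation} is a cocomplete dg category $\sC$ with an action of $\Dmod(G_F)$. We write $\langle S\rangle$ for the subrepresentation generated by a collection $S$ of objects. We call $\sC$ \emph{Iwahori-generated} if $\sC=\langle\sC^I\rangle$.

\sss We begin with the spectral side. Let $\cN\subset\check\fg\simeq\check\fg^*$ be the dual nilpotent cone, and let $\wt\cN$ and $\wt\fg$ be the Springer and Grothendieck--Springer resolutions for $\chG$. Bezrukavnikov's equivalence reads
$$\sM:=\Dmod(I^+\bs G_F/I)\simeq\IndCoh(Z'/\chG),\qquad Z'=\wt\fg\times_{\check\fg}\wt\cN .$$
For a closed $\chG$-stable subset $Y\subset\cN$, let $\sM_Y\subset\sM$ consist of the objects whose singular codirections, in the sense of \cite{AG}, lie in $Y$. For an Iwahori-generated $\sC$, put
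$$\sC_Y:=\langle\, m\star c \;:\; m\in\sM_Y,\ c\in\sC^I\,\rangle .$$
This is the part of $\sC$ whose Langlands parameter has singular support in $Y$. (Using the $I$-equivariant Hecke category in place of $\sM$ gives the same subrepresentation.) Thus $\sC_{\{0\}}$ is the tempered part and $\sC_\cN=\sC$.

\sss On the automorphic side, let $f\in\fg(F)$ be nilpotent, and complete it to an $\mathfrak{sl}_2$-triple $(e,h,f)$ over $F$. Let $N_f\subset G_F$ be the unipotent group whose Lie algebra is the sum of the eigenspaces of $\on{ad}h$ with eigenvalue at least $2$. It has the character $\psi=\on{Res}\,(f,-)\,dt/t$, where $(-,-)$ is the Killing form. The \emph{generalized Whittaker model} of $\sC$ is the full subcategory
$$\Wh_f(\sC):=\sC^{N_f,\psi}\subset\sC .$$

The element $f$ is conjugate to a nilpotent element in the Levi factor of a parahoric subalgebra. To such a pair, Sommers' duality \cite{So} attaches an orbit $d(f)\subset\cN$; see Definition \ref{d:dual}. It depends on the $G(F)$-orbit of $f$, and not only on the geometric orbit. Every orbit in $\cN$ is of the form $d(f)$.

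\begin{introthm}\label{t:A}
For every Iwahori-generated representation $\sC$ and every nilpotent $f\in\fg(F)$,
$$\langle\Wh_f(\sC)\rangle=\sC_{\ol{d(f)}} .$$
\end{introthm}

\begin{exmp}
If $f$ is regular then $d(f)=0$, and one recovers the relation between Whittaker models and temperedness. For $G=SO_5$, the subregular orbit has two forms over $F$. The split form is dual to the subregular orbit of $\mathfrak{sp}_4$. The ramified form is dual to the minimal orbit, which is not special.
\end{exmp}

\sss Let $\SSu(\sC)$ be the set of orbits $O\subset\cN$ with $\sC_{\ol O}\neq\sC_{\ol O\setminus O}$. Write $\leq$ for the closure order and $d_{BV}$ for Barbasch--Vogan duality.

\begin{introcor}\label{c:B}
Let $\sC$ be Iwahori-generated.
\begin{enumerate}[(1)]
\item One has $\Wh_f(\sC)\neq0$ if and only if $d(f)\geq O$ for some $O\in\SSu(\sC)$.
\item The maximal geometric orbits of elements $f$ with $\Wh_f(\sC)\neq0$ are the maximal elements of $d_{BV}(\SSu(\sC))$. In particular, they are special.
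\end{enumerate}
\end{introcor}

Part (2) is the categorical form of Jiang's conjecture, including sharpness, and of M{\oe}glin's theorem on specialness \cite{Mo}.

\sss Although Theorem \ref{t:A} is local, our proof passes through a global statement. Fix a smooth projective curve and a point on it with coordinate $t$. Let $\cX$ be the moduli of $G$-bundles with a trivialization on the formal disk at this point, and with any fixed level structure elsewhere. Then $G_F$ acts on $\cX$.

A cotangent vector to $\cX$ is a Higgs field. We write its expansion at the point as $\phi\,dt/t$, and call $\phi\in\fg(F)$ its \emph{moment}. For a sheaf $\cF$ on $\cX$, let $\WF(\cF)\subset\fg(F)$ be the union of the $G(F)$-orbits of the moments of the covectors in its singular support. Closures in $\fg(F)$ are taken in the $t$-adic topology.

\begin{introthm}\label{t:C}
Let $\cF$ be an $I$-equivariant perverse sheaf on $\cX$ with nilpotent singular support. For nilpotent $f\in\fg(F)$, the following are equivalent.
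\begin{enumerate}[(1)]
\item $f\in\ol{\WF(\cF)}$.
\item $\Wh_f\langle\cF\rangle\neq0$.
\item $d(f)\geq O$ for some $O\in\SSu\langle\cF\rangle$.
\end{enumerate}
\end{introthm}

So the singular support of a constructible sheaf and the singular support of its Langlands parameter are related by Sommers duality. The equivalence of (1) and (2) is a geometric analogue of the theorem of M{\oe}glin and Waldspurger \cite{MW}, valid for all orbits and not only maximal ones.

For the projective line with Iwahori level at $\infty$, the space $\cX$ is Kashiwara's thick flag scheme. Its simple $I$-equivariant perverse sheaves $\IC^w$ are indexed by the extended affine Weyl group $W$. Let $O_w\subset\cN$ be the orbit attached by Lusztig to the two-sided cell of $w$.

\begin{introcor}\label{c:D}
For all $w\in W$, one has $\ol{\WF(\IC^w)}=\{f \text{ nilpotent}: d(f)\geq O_w\}$.
\end{introcor}

\sss Let us place these results among earlier ones. For categories acted on by a finite-dimensional reductive group, Dhillon and F{\ae}rgeman \cite{DF} characterized automorphic singular support by generalized Whittaker models. For sheaves on $\on{Bun}_G$, F{\ae}rgeman and Raskin \cite{FR} related temperedness, Whittaker coefficients and singular support, which concerns the regular orbit. Lysenko \cite{Ly} conjectured an extension to all orbits in the unramified global setting. For $p$-adic groups, Okada \cite{Ok} and Ciubotaru--Mason-Brown--Okada \cite{CMO} used Sommers duality to compute wave front sets of unipotent representations with real infinitesimal character. They build on the passage to parahoric subgroups due to Barbasch--Moy \cite{BM} and DeBacker \cite{De}.

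Our results have two limitations. They concern only the Iwahori-generated part of the correspondence. They also identify the subrepresentation generated by $\Wh_f(\sC)$, but do not give a spectral description of the category $\Wh_f(\sC)$ itself. We take $G$ adjoint so that the results we quote apply as stated.

\subsection{Organization of the paper}

\sss In Section \ref{s:spec} we work on the spectral side, and show that $\sM_Y$ is generated by the tilting sheaves in the cells belonging to $Y$. In Section \ref{s:whit} we approximate $N_f$ by compact open subgroups, and prove one inclusion of Theorem \ref{t:A}. In Section \ref{s:micro} we study singular supports on $\cX$. In Section \ref{s:main} we test the other inclusion on the thick flag scheme, and deduce the remaining statements.

\medskip
\noindent{\bf Conventions and notation.} Perverse sheaves are regarded as regular holonomic D-modules. Generation means generation under colimits and shifts. We write $*$ for the action of $\Dmod(G_F)$, and $\star$ for convolution in Hecke categories and their modules. If $K\subset G_F$ is a pro-unipotent subgroup on which $\psi$ is a character, $\e_K$ denotes the idempotent such that $\e_K*-$ is $*$-averaging with respect to $(K,\psi)$. See \cite{Ber} for this formalism. If $K=AB$ for closed subgroups $A$ and $B$, then $\e_K\simeq\e_A*\e_B$. The equality $K=AB$ holds as soon as the Lie algebras of $A$ and $B$ span that of $K$.

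\section{Singular support in the spectral affine Hecke category}\label{s:spec}

\subsection{Overview}

\sss The main result of this section is Theorem \ref{t:tilt}, which describes $\sM_Y$ by tilting sheaves. We obtain it from Bezrukavnikov's description of classical supports by linear Koszul duality. The idea that Koszul duality computes supports of tilting objects goes back to \cite{Be06}.

\subsection{Recollections}

\sss\label{ss:tilt} For $w\in W$, let $\Delta_w,\nabla_w,\IC_w,T_w\in\sM$ be the standard, costandard, simple and indecomposable tilting sheaves, and put $\delta=\Delta_1$. Let $\sH=\Dmod(I\bs G_F/I)$, and let $\sH_c\subset\sH$ consist of the bounded constructible complexes with finite-dimensional support. Let $\wh\sH$ be the free-monodromic Hecke category, with objects $\wh\delta,\wh\Delta_w,\wh\nabla_w,\wh T_w$. We use the following facts from \cite{BY,Yu} and \cite[\S5.3]{CD}.
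\begin{enumerate}[(T1)]
\item For a simple reflection $s$, the wall-crossing functor $\wh T_s\star-$ is defined on the $I$-monodromic objects of any representation, as a composite of two averaging functors. It is self-adjoint, and $t$-exact on categories of sheaves. The object $\wh T_w$ is a summand of $\wh T_{s_1}\star\cdots\star\wh T_{s_n}\star\wh\Delta_\omega$ for a reduced expression $w=s_1\cdots s_n\omega$, and its adjoint is $\wh T_{w^{-1}}$. If $c$ is $I$-equivariant, then $\wh T_w\star c\simeq T_w\star c$.
\item Identify the Grothendieck group with $\mathbb Z[W]$ by $[\Delta_w]=w$. Then $[T_w]$ is the Kazhdan--Lusztig basis element $C'_w$ specialized at $1$. The sheaf $\wh T_u\star T_w$ is tilting, with class $[T_u][T_w]$. A tilting sheaf is determined by its class.
\end{enumerate}
We write $w\leq_{LR}u$ for the two-sided preorder, in which $1$ is maximal.

\sss Put $Z_\fg=\wt\fg\times_{\check\fg}\wt\fg$, with completion $\wh Z_\fg$ along $\cN$, and let $Z_\cN=\wt\cN\times_{\check\fg}\wt\cN$ be the derived fiber product. For a finite simple reflection $s$ with simple root $\alpha$ of $\chG$, let $Z_s\subset Z_\fg$ be the fiber square of $\wt\fg$ over the corresponding partial Grothendieck--Springer resolution. Let $Y_s\subset Z_\cN$ be the component indexed by $s$. We need the following results of Bezrukavnikov.
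\begin{enumerate}[(B1)]
\item There are monoidal equivalences $\wh\sH\simeq\Coh(\wh Z_\fg/\chG)$ and $\sH_c\simeq\Coh(Z_\cN/\chG)$, and $\sM\simeq\IndCoh(Z'/\chG)$ is an equivalence of bimodules \cite{Be16}, \cite[\S6]{CD}.
\item In both monoidal equivalences, the Wakimoto sheaf of weight $\lambda$ corresponds to the line bundle $\cO_\Delta(\lambda)$ on the diagonal. Up to shift, $\wh T_s$ corresponds to the completion of $\cO_{Z_s}$, and $\IC_s$ corresponds to $\cO_{Y_s}(-\rho,\rho-\alpha)$ \cite{Be16,BL}.
\item An object of $\sH_c$ is supported over a closed subset $Y\subset\cN$ if and only if all its simple constituents $\IC_w$ satisfy $O_w\subset Y$ \cite[Theorems 54 and 55]{Be16}. Moreover, $O_w\leq O_u$ if and only if $w\leq_{LR}u$ \cite[Theorem 4]{Be09}.
\end{enumerate}
Here we use the normalization of \cite{Be16}. That of \cite{CD} differs by Verdier and Grothendieck--Serre duality. These preserve the $T_w$ and singular supports, so Theorem \ref{t:tilt} holds in both normalizations.

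Convolution preserves conditions on singular codirections which come from the base \cite[\S3.2]{CD}. Hence $\sM_Y$ is stable under the left action of $\wh\sH$ and the right action of $\sH$.

\subsection{Linear Koszul duality}

\sss Let $\sK_\fg=\Coh(Z_\fg/\chG\times\mathbb G_m)$ and $\sK_\cN=\Coh(Z_\cN/\chG\times\mathbb G_m)$, where $\mathbb G_m$ acts by dilation. In these categories, a \emph{shift} means a combination of cohomological and grading shifts. Mirkovi\'c and Riche \cite{MR} construct a linear Koszul duality
$$\kappa:\sK_\fg\xrightarrow{\ \sim\ }\sK_\cN$$
which takes shifts to shifts, and has the following properties.
\begin{enumerate}[(K1)]
\item It is compatible with convolution, and $\kappa(\cO_\Delta(\lambda))\simeq\cO_\Delta(\lambda)$.
\item Up to shift, $\kappa(\cO_{Z_s})\simeq\cO_{Y_s}(-\rho,\rho-\alpha)$.
\item The singular codirections of $A$ lie in $Y$ if and only if $\kappa(A)$ is supported over $Y$.
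\end{enumerate}

The functor of \cite{MR} is contravariant and inverts line bundles. We have composed it with Grothendieck--Serre duality on $Z_\fg$. Since $\wt\fg$ and $Z_s$ are Calabi--Yau, this duality is monoidal and fixes $\cO_{Z_s}$ up to shift. It also inverts line bundles and preserves singular supports. The twist in (K2) is normalized by conjugating by a line bundle.

Property (K3) is a consequence of the construction. The scheme $Z_\fg$ is the zero fiber of the difference map $\wt\fg\times\wt\fg\to\check\fg$, so its structure sheaf is a Koszul complex on $\Lambda(\check\fg^*)$. The functor $\kappa$ replaces this exterior algebra by $\on{Sym}(\check\fg)$. It therefore carries the cohomological operators $\on{Sym}(\check\fg[-2])$, which define singular support \cite[\S5]{AG}, to multiplication by functions on $\check\fg^*$.

\sss An object $A\in\sK_\fg$ has two images. Forgetting the grading and completing gives $\wh A\in\wh\sH$. Applying $\kappa$ and forgetting the grading gives $A^\kappa\in\sH_c$. Call a pair of objects of $\wh\sH$ and $\sH_c$ a \emph{Koszul pair} if, up to shifts, it has the form $(\wh A,A^\kappa)$. Koszul pairs are closed under convolution.

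\begin{lemma}\label{l:pairs}
For every simple affine reflection $s$ and every $\omega$ of length zero, $(\wh T_s,\IC_s)$ and $(\wh\Delta_\omega,\Delta_\omega)$ are Koszul pairs.
\end{lemma}

\begin{proof}
For any simple affine reflection $s$ there are triangles
$$\wh\Delta_s\to\wh T_s\to\wh\delta\to\wh\Delta_s[1],\qquad \Delta_s[-1]\to\IC_s[-1]\to\delta\to\Delta_s .$$
In each, the map into the unit and the map out of the unit generate their total Hom spaces as modules over the total endomorphism ring of the unit. This is the usual calculation in rank one.

Suppose $A$ realizes the pair $(\wh T_s,\IC_s)$. By $\kappa$, the bigraded module $\Hom^\bullet(A,\cO_\Delta)$ is cyclic over $\on{End}^\bullet(\cO_\Delta)$. Let $a$ be a homogeneous generator. Both images of $a$ are generators, so they agree with the maps above up to a unit. Hence the cone of $a$ realizes $(\wh\Delta_s,\Delta_s)$. Conversely, if $A$ realizes $(\wh\Delta_s,\Delta_s)$, the cone of a homogeneous generator of $\Hom^\bullet(\cO_\Delta,A)$ realizes $(\wh T_s,\IC_s)$. The dual triangles give the same statements for $(\wh\nabla_s,\nabla_s)$.

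By (B2), (K1) and (K2), the Wakimoto sheaves form Koszul pairs, as do $(\wh T_s,\IC_s)$ for finite $s$. So do the standard and costandard objects of the finite simple reflections. These objects give the generators of the extended affine braid group and their inverses. Therefore $(\wh\Delta_w,\Delta_w)$ is a Koszul pair for all $w\in W$, and the converse above finishes the proof.
\end{proof}

\begin{lemma}\label{l:lifts}
For each $w\in W$ there is $A_w\in\sK_\fg$ such that $\wh A_w\star\delta\simeq T_w$ and $A_w^\kappa$ is a shift of $\IC_w$.
\end{lemma}

\begin{proof}
Take a reduced expression $w=s_1\cdots s_n\omega$. By Lemma \ref{l:pairs} there is $A$ with
$$\wh A\simeq\wh T_{s_1}\star\cdots\star\wh T_{s_n}\star\wh\Delta_\omega ,$$
and with $A^\kappa$ a shift of the semisimple complex $\IC_{s_1}\star\cdots\star\IC_{s_n}\star\Delta_\omega$.

The algebra of degree zero endomorphisms of $A^\kappa$ is finite dimensional, and is graded by the $\mathbb G_m$-action. So it has a complete set of primitive orthogonal idempotents of weight zero. Thus $A=\bigoplus_jA_j$, where each $A_j^\kappa$ is a shift of a simple sheaf. Each $\wh A_j\star\delta$ is a summand of a tilting sheaf, hence tilting.

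A graded lift of $\IC_y$ is unique up to shift. So the tilting sheaf $\wh A_j\star\delta$ depends only on the element $y$ such that $A_j^\kappa$ is a shift of $\IC_y$, and not on $j$ or on $w$. Call it $T'_y$. If $m_y$ is the total multiplicity of $\IC_y$ in $A^\kappa$, then
$$\sum_y m_y[T'_y]=(1+s_1)\cdots(1+s_n)\omega=\sum_y m_y[T_y],$$
by (T2) and the Kazhdan--Lusztig description of the $m_y$. We have $m_w=1$, and all other $y$ which occur are shorter than $w$. By induction $[T'_w]=[T_w]$, so $T'_w\simeq T_w$.
\end{proof}

\subsection{Tilting sheaves and singular support}

\begin{thm}\label{t:tilt}
The category $\sM_Y$ is generated by the tilting sheaves $T_w$ with $O_w\subset Y$.
\end{thm}

\begin{proof}
Let $\sK_{\cN,Y}\subset\sK_\cN$ consist of the objects supported over $Y$. By (B3), after forgetting the grading, the objects $\kappa(A_w)$ with $O_w\subset Y$ generate the sheaves supported over $Y$. A graded object orthogonal to all their shifts remains orthogonal to them after forgetting the grading. So their shifts generate $\sK_{\cN,Y}$ as a thick subcategory. By (K3), the shifts of these $A_w$ generate the thick subcategory of $\sK_\fg$ with singular codirections in $Y$.

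The functor $A\mapsto\wh A\star\delta$ is pullback along the affine quasi-smooth map $Z'/\chG\to Z_\fg/\chG\times\mathbb G_m$. Over a point of $Z'$ with Borel subalgebras $\mathfrak b_1,\mathfrak b_2$, the singular codirections of $Z_\fg$ lie in $\mathfrak n_1\cap\mathfrak n_2$ and those of $Z'$ lie in $\mathfrak n_1\cap\mathfrak b_2$. These spaces are equal, and both sets are cut out in them by the same equation. By \cite[Proposition 7.6.4 and \S9.2]{AG}, the pullbacks of the coherent complexes with singular codirections in $Y$ therefore generate $\sM_Y$. We conclude by Lemma \ref{l:lifts}.
\end{proof}

\begin{prop}\label{p:cell}
Let $\sW\subset\Dmod(\Fl)$ be a subrepresentation stable under the right action of $\sH$. If $T_u\in\sW$, then $\sM_{\ol{O_u}}\subset\sW$.
\end{prop}

\begin{proof}
Let $O_w\leq O_u$, so that $w\leq_{LR}u$. By (T2), $T_w$ is a summand of $\wh T_a\star\wh T_u\star T_b$ for some $a,b\in W$. The sheaf $\wh T_u\star T_b$ is an iterated extension of objects $\wh T_u\star\Delta_y\simeq T_u\star\Delta_y$, which lie in $\sW$. By (T1), the functor $\wh T_a\star-$ preserves $\sW\cap\sM$. So $T_w\in\sW$, and Theorem \ref{t:tilt} applies.
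\end{proof}

\section{Whittaker models for loop groups}\label{s:whit}

\subsection{Overview}

\sss We put $f$ in a normal form, and compare $\Wh_f$ with invariants for compact open subgroups. We then prove the inclusion $\sC_{\ol{d(f)}}\subset\langle\Wh_f(\sC)\rangle$ by a calculation on the reductive quotient of a parahoric.

\subsection{Normal forms and duality}

\sss The triple $(e,h,f)$ gives a homomorphism $SL_2(\bC)\to G(F)$ with bounded image. It fixes a point $x$ of the building, and we may conjugate it into a Levi factor of the parahoric $P$ at $x$; compare \cite{De}. We may thus assume that $x$ is a rational point of the closed fundamental alcove, that $(e,h,f)$ lies in the Lie algebra $\fl$ of the standard Levi factor $L\subset P$, and that $h$ is the derivative of a cocharacter $\gamma$ of the maximal torus.

Then $\fg(F)$ is the completed direct sum of subspaces $\fg_{r,i}$. Here $r$ is the Moy--Prasad degree at $x$, and $i$ is the eigenvalue of $\on{ad}h$, which takes finitely many values. The Lie algebra $\fl$ is the part with $r=0$, and the radical $\fp^+$ of $\fp$ is the part with $r>0$. The residue pairing identifies $\fg_{r,i}$ with the dual of $\fg_{-r,-i}$. We have $f\in\fg_{0,-2}$. We extend $\psi$ by the same formula to a linear form on $\fg(F)$, which vanishes on all summands other than $\fg_{0,2}$.

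\sss\label{ss:finite} Let $\cB=P/I$ be the flag variety of $L$, and let $W_L\subset W$ be its Weyl group, with longest element $w_L$. For $v\in W_L$, the $L$-saturation of the moment image of the singular support of $\IC_v$ is the closure of the special orbit of $\fl$ attached to the two-sided cell of $v$ \cite{BB,Jo,BV}. This identifies the order on two-sided cells of $W_L$ with the closure order on special orbits \cite{Ge}. Let
$$\Sigma=\{v\in W_L: f\text{ lies in this orbit closure}\}.$$
There is a smallest special orbit of $\fl$ whose closure contains $f$. Let $\mathbf c$ be its cell. Then $\Sigma=\{v:v\geq_{LR}\mathbf c\}$.

\begin{defn}\label{d:dual}
We set $d(f)=O_{vw_L}$ for any $v\in\mathbf c$.
\end{defn}

Multiplication by $w_L$ reverses the order on cells of $W_L$. So (B3) gives
\begin{equation}\label{e:sigma}
O_{vw_L}\leq d(f)\qquad\text{for all }v\in\Sigma .
\end{equation}
By \cite[\S6]{Lu}, the Springer representation of $d(f)$ is the truncated induction of the special representation of $\mathbf cw_L$. This is Sommers' definition of his duality \cite{So}. Every two-sided cell of $W$ meets a finite standard parabolic subgroup \cite[Theorem 4.8]{Lu}, so $d$ is surjective. We will not need to know in advance that $d(f)$ is independent of the normal form.

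\subsection{Compact open approximations}

\sss For real $s>0$ and integers $n\geq1$, define Moy--Prasad subgroups $K_s$ and $J_n$ by their Lie algebras
$$\mathfrak k_s=\wh\bigoplus_{r+si>s}\fg_{r,i},\qquad \mathfrak j_n=\wh\bigoplus_{r+ni>3n/2}\fg_{r,i}.$$
The form $\psi$ vanishes on their derived subalgebras, so it is a character of both. For small $s$, the group $K_s$ equals
$$K:=U\cdot P^+,\qquad U=N_f\cap L .$$

The next lemma extends Raskin's construction for regular $f$ \cite{Ra}. We use the method of deforming the grading from \cite{GGS}.

\begin{lemma}\label{l:up}
For any representation $\sC$, one has $\sC^{K,\psi}\subset\langle\Wh_f(\sC)\rangle$.
\end{lemma}

\begin{proof}
The group $K_s$ changes only at a discrete set of values of $s$. Let $s$ be such a value, and let $K_-$ and $K_+$ be the groups just before and just after it. Then $\mathfrak k_\pm=\mathfrak k_s\oplus V_\pm$, where
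$$V_+=\bigoplus_{r+si=s,\ i\geq2}\fg_{r,i},\qquad V_-=\bigoplus_{r+si=s,\ i\leq0}\fg_{r,i}.$$
The group $K_+$ normalizes $K_-$. Conjugation by $\exp(a)$, for $a\in V_+$, changes $\psi|_{K_-}$ by the linear form $b\mapsto\pm\psi([a,b])$ on $V_-$. This form is nonzero if $a\neq0$. Indeed, $\on{ad}f$ is injective on $\fg_{r,i}$ for $i\geq1$, and $\fg_{r,i-2}$ is dual to the summand $\fg_{-r,2-i}$ of $V_-$.

Consider the holonomic complex $\e_{K_-}*\e_{K_+}*\e_{K_-}$, and put $m=\dim V_+$. Its $!$-restriction to the coset of $\exp(a)$ is $\e_{K_-}*\delta_{\exp(a)}*\e_{K_-}[-2m]$, which vanishes for $a\neq0$. Therefore
$$\e_{K_-}*\e_{K_+}*\e_{K_-}\simeq\e_{K_-}[-2m].$$
So for $c\in\sC^{K_-,\psi}$, the object $c'=\e_{K_+}*c[2m]$ satisfies $\e_{K_-}*c'\simeq c$. The counit of averaging gives a map $c\to c'$.

The summands of $\mathfrak k_-$ with $i\leq1$ have $r>0$, so $K_-=(K_-\cap K)(K_-\cap N_f)$. The object $c'$ is equivariant for $K_-\cap N_f$. It follows that $c\to c'$ becomes an isomorphism after applying $\e_K*-$.

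Start with $c_0\in\sC^{K,\psi}$ and iterate, obtaining $c_0\to c_1\to\cdots$. The groups $K_s\cap N_f$ increase with $s$ and exhaust $N_f$. So the colimit $c_\infty$ lies in $\Wh_f(\sC)$. Finally, $\e_K*c_\infty\simeq c_0$.
\end{proof}

\begin{lemma}\label{l:down}
For any representation $\sC$, one has $\Wh_f(\sC)\subset\langle\sC^{J_n,\psi}:n\geq1\rangle$.
\end{lemma}

\begin{proof}
Let $\Gamma_n$ be the subgroup given by $r>n/2$, on which $\psi$ is trivial. The summands of $\mathfrak j_n$ with $i\leq1$ have $r>n/2$, so $J_n=(J_n\cap\Gamma_n)(J_n\cap N_f)$. For $c\in\Wh_f(\sC)$ this gives
$$\e_{\Gamma_n}*\e_{J_n}*c\simeq\e_{\Gamma_n}*c .$$
The $\Gamma_n$ form a basis of neighborhoods of the identity, so $c$ is the colimit of the objects $\e_{\Gamma_n}*c$.
\end{proof}

\begin{lemma}\label{l:scale}
Let $S\subset\fg(F)$ be a $G(F)$-stable set of nilpotent elements.
\begin{enumerate}[(1)]
\item If $S$ meets $\bC^\times f+\mathfrak j_n^\perp$ for some $n$, then $S$ meets $f+\fp^+$.
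\item The set $S$ meets $f+\fp^+$ if and only if $f\in\ol S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Jacobson--Morozov theorem, $S$ is stable under multiplication by squares in $F^\times$. So it is stable under $\bC^\times$ and under $\sigma_n=t^{2n}\Ad\gamma(t^n)$. The operator $\sigma_n$ fixes $f$ and sends $\fg_{r,i}$ to $\fg_{r+n(i+2),i}$.

The space $\mathfrak j_n^\perp$ is given by $r+ni\geq-3n/2$, so $\sigma_n(\mathfrak j_n^\perp)\subset\fp^+$. This proves (1).

For (2), the set $f+\fp^+$ is an open neighborhood of $f$, which gives one implication. For the other, in each degree $r$ the kernel of $\on{ad}e$ is a complement to the image of $\on{ad}f$. By successive approximation, any element of $f+\fp^+$ is $P^+$-conjugate to some $f+z$ with $[e,z]=0$. The components of $z$ have $i\geq0$, so $\sigma_n(f+z)$ tends to $f$.
\end{proof}

\subsection{The reductive quotient}

\sss\label{ss:ringel} Let $\sM_L\subset\sM$ consist of the objects supported on $\cB$. This is the derived category of modules over a finite-dimensional algebra. By \cite{BBM}, the projective cover and the injective hull of $\IC_v$ in its heart are
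$$P_v\simeq T_{vw_L}\star\Delta_{w_L},\qquad I_v\simeq T_{vw_L}\star\nabla_{w_L}.$$

Let $\mathfrak m\subset\fl$ be the sum of $\on{Lie}U$ and a Lagrangian subspace of $\fg_{0,1}$. We use the following theorem of Ginzburg \cite[\S4]{Gi}. If $V$ is a Harish-Chandra bimodule of finite length for $\fl$, then the one-sided Lie algebra homology $H_j(\mathfrak m,V\otimes\psi)$ vanishes for $j>0$. For $j=0$, it is nonzero if and only if $f$ lies in the associated variety of $V$. The same holds for $-\psi$, since $-f$ is conjugate to $f$.

\begin{lemma}\label{l:inj}
For $v\in\Sigma$, the object $I_v$ lies in the $\Dmod(L)$-submodule of $\Dmod(\cB)$ generated by $\Dmod(\cB)^{U,\psi}$.
\end{lemma}

\begin{proof}
Verdier duality identifies $\Dmod(\cB)$ with its dual category. The continuous functor
$$\Psi(M)=C_\bullet(\mathfrak m,\Gamma(\cB,M)\otimes\psi^{\pm1})$$
factors through averaging with respect to $\exp(\mathfrak m)$ and a character. So for a suitable choice of sign, it is given by pairing with an object $Q\in\Dmod(\cB)^{U,\psi}$.

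Let $\mathbb W$ be the endofunctor of weak $L$-averaging. It is convolution with the D-module of differential operators on $L$, up to shift. On global sections it is
$$\Gamma(\mathbb WM)=\cO(L)\otimes\Gamma(M),$$
where $\xi\in\fl$ acts at the point $g\in L$ through $\Ad(g^{-1})\xi$. This module is weakly $L$-equivariant and has a central character. So it is a union of Harish-Chandra bimodules of finite length.

By Beilinson--Bernstein localization and Ginzburg's theorem, $\Psi\circ\mathbb W$ is $t$-exact. It is nonzero on $\IC_v$ for $v\in\Sigma$. Indeed, evaluation at $1\in L$ maps some finite length subbimodule $V$ onto $\Gamma(\IC_v)$. The associated variety of $V$ is $L$-stable, and contains that of $\Gamma(\IC_v)$. The latter is the moment image of the singular support of $\IC_v$ \cite{BB}. So the associated variety of $V$ contains $f$.

The restriction of $\Psi\circ\mathbb W$ to $\sM_L$ is given by pairing with an object $E\in\sM_L$. It is obtained from $Q$ by the transpose of $\mathbb W$, followed by averaging over the unipotent radical of the Borel subgroup of $L$. Both operations are convolutions with D-modules on $L$, so $E$ lies in the submodule in question.

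For compact $M\in\sM_L$ we have $\Hom(M,E)\simeq\Psi(\mathbb W\,\mathbb DM)$. Thus $E$ is an injective object of the heart, and $\Hom(\IC_v,E)\neq0$ for $v\in\Sigma$. So $I_v$ is a summand of $E$.
\end{proof}

\begin{prop}\label{p:lower}
For Iwahori-generated $\sC$, one has $\sC_{\ol{d(f)}}\subset\langle\sC^{K,\psi}\rangle\subset\langle\Wh_f(\sC)\rangle$.
\end{prop}

\begin{proof}
The subrepresentation $\sW=\langle\Dmod(\Fl)^{K,\psi}\rangle$ is stable under the right action of $\sH$. Since $P^+$ acts trivially on $\cB$, Lemma \ref{l:inj} shows that $I_v\in\sW$ for $v\in\mathbf c$. As $\nabla_{w_L}$ is invertible, $T_{vw_L}\in\sW$. Proposition \ref{p:cell} gives $\sM_{\ol{d(f)}}\subset\sW$.

For $c\in\sC^I$, the functor $-\star c:\Dmod(\Fl)\to\sC$ is equivariant, so it sends $\sW$ into $\langle\sC^{K,\psi}\rangle$. This proves the first inclusion. The second is Lemma \ref{l:up}.
\end{proof}

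\section{Wave front sets of automorphic sheaves}\label{s:micro}

\subsection{Overview}

\sss We keep the normal form of $f$, and put $Y=\ol{d(f)}$. We prove two implications for sheaves on $\cX$. A sheaf killed by $\sM_Y$ has no moments near $f$, and a sheaf with no moments near $f$ has no Whittaker averages. We then recall the Radon transform.

Every sheaf considered is equivariant for a compact open subgroup of $G_F$. It therefore lives on a smooth stack locally of finite type, and statements about singular support can be checked on smooth charts. The moment of a covector in the singular support of a sheaf annihilates the Lie algebra of any group for which the sheaf is equivariant. For $I$, this says that the moment lies in $\mathfrak i^+=\on{Lie}I^+$.

\subsection{Singular support and convolution}

\begin{lemma}\label{l:conv}
Let $\cF$ be an $I$-equivariant perverse sheaf on $\cX$.
\begin{enumerate}[(1)]
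\item If $\cK$ is a constructible complex on $\Fl$ with finite-dimensional support, then $\WF(\cK\star\cF)\subset\WF(\cF)$.
\item If $\cK$ is supported on $\cB$, then every moment of $\SSu(\cK\star\cF)$ lies in $\fp$, and its image in $\fl$ lies in the moment image of $\SSu(\cK)\subset T^*\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
By d\'evissage and resolution of singularities, we may assume that $\cK$ is pushed forward from a smooth projective variety $S$ mapping to $\Fl$. In (2) we take $S=\cB$. Then $\cK\star\cF$ is the pushforward of a twisted external product along the proper action map $S\,\wt\times\,\cX\to\cX$.

By \cite[Proposition 5.4.4]{KS}, a covector $\xi\in\SSu(\cK\star\cF)$ pulls back, at some point $(g,p)$, to a covector in the singular support of the twisted product. Its component along $\cX$ is $g^{-1}\xi$, which must lie in $\SSu(\cF)$. This proves (1).

In (2) we have $g\in P$, so the moment of $\xi$ lies in $\Ad(g)\mathfrak i^+\subset\fp$. The action map is $P$-equivariant, so $\xi$ and its pullback have the same $P$-moment. For the pullback, this is the moment of its component along $\cB$, which lies in $\SSu(\cK)$.
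\end{proof}

\sss Let $\cS$ be the class of $I$-equivariant perverse sheaves $\cF$ on $\cX$ with $\sM_Y\star\cF=0$. By Theorem \ref{t:tilt} and (T1), it is defined by the vanishing of $t$-exact functors. Also $\sM_Y$ is stable under the right action of $\sH$. So for $\cF\in\cS$ and $\cK\in\sH_c$, all perverse cohomology sheaves of $\cK\star\cF$ lie in $\cS$.

Let $\Lambda\subset T^*\cX$ be the union of the singular supports of the members of $\cS$. The next lemma lets us move a covector around the affine Springer fiber of its moment. Lower bounds for singular support from isolated intersections are also used in \cite{FR,Ta}.

\begin{lemma}\label{l:move}
Let $\xi\in\Lambda$ have moment $\phi$, and let $g\in G(F)$ satisfy $\Ad(g)\phi\in\mathfrak i^+$. Then $g\xi\in\Lambda$.
\end{lemma}

\begin{proof}
The set $\Lambda$ is stable under $I$ and under elements of length zero. So we may assume that $g$ represents an element of $W$ with reduced expression $s_k\cdots s_1$. A positive affine root made negative by $s_j\cdots s_1$ is made negative by $g$. Hence $\Ad(s_j\cdots s_1)\phi\in\mathfrak i^+$ for every $j$, and it suffices to treat a simple reflection $s$.

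Let $P_s\supset I$ be the corresponding parahoric. Then $\phi\in\mathfrak i^+\cap\Ad(s)\mathfrak i^+=\fp_s^\perp$. So $\xi$ is the pullback of a covector $\eta$ along the $\mathbb P^1$-bundle $\pi:I\bs\cX\to P_s\bs\cX$. The pullbacks of $\eta$ at the points of the fiber form a projective line $\ell$, which contains $\xi$ and $s\xi$.

Choose $\cF\in\cS$ with $\xi\in\SSu(\cF)$. If $\ell\subset\SSu(\cF)$, we are done. Otherwise $\ell\cap\SSu(\cF)$ is finite and nonempty. We claim that then $\eta\in\SSu(\pi_*\cF)$.

Pass to a smooth chart of the base, of dimension $n$. Let $H$ be the hypersurface of covectors pulled back from the base, and let $q$ be its projection to the cotangent bundle of the base. The restriction of $q$ to $H\cap\SSu(\cF)$ is proper, and has a finite fiber over $\eta$. So it is finite over a neighborhood of $\eta$. Its image is isotropic, so over that neighborhood $H\cap\SSu(\cF)$ has dimension at most $n$. Thus $H$ meets $\SSu(\cF)$ properly there. By \cite[Proposition 9.4.2]{KS}, the characteristic cycle of $\pi_*\cF$ is
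$$\pm\,q_*\big(H\cdot\on{CC}(\cF)\big).$$
As $\cF$ is perverse, all multiplicities near $\eta$ have the same sign. So the support of this cycle contains $\eta$, which proves the claim.

It follows that $\ell\subset\SSu(\pi^*\pi_*\cF)$. But $\pi^*\pi_*\cF$ is a shift of $\IC_s\star\cF$, whose cohomology sheaves lie in $\cS$.
\end{proof}

\subsection{Two implications}

\begin{prop}\label{p:nomoment}
If $\cF\in\cS$, then $\WF(\cF)$ does not meet $f+\fp^+$.
\end{prop}

\begin{proof}
Suppose it does. Conjugate further by an element of $L$ which moves $f$ into $\mathfrak i^+$. By Lemma \ref{l:move}, we obtain $\cF'\in\cS$ and a covector in $\SSu(\cF')$ whose moment has image in $\fl$ conjugate to $f$.

In $\sM_L$ there is a triangle $\delta'\to\delta\to\delta''$, where $\delta'$ lies in the subcategory generated by the $P_v$ with $v\in\Sigma$, and $\delta''$ is right orthogonal to these. The cohomology sheaves of $\delta''$ then have only constituents $\IC_v$ with $v\notin\Sigma$.

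By \eqref{e:sigma}, Section \ref{ss:ringel} and Theorem \ref{t:tilt}, we have $\delta'\in\sM_Y$. Therefore $\cF'\simeq\delta''\star\cF'$. Convolution with $\cF'$ is continuous and has bounded amplitude on $\sM_L$. So locally every constituent of $\cF'$ occurs in a cohomology sheaf of $\IC_v\star\cF'$ for some $v\notin\Sigma$. By Lemma \ref{l:conv}(2) and the definition of $\Sigma$, no moment of $\SSu(\cF')$ has image in $\fl$ conjugate to $f$. This is a contradiction.
\end{proof}

\begin{prop}\label{p:noaverage}
Let $\cF$ be an $I$-equivariant perverse sheaf with nilpotent singular support, such that $\WF(\cF)$ does not meet $f+\fp^+$. Then $\langle\cF\rangle^{J_n,\psi}=0$ for all $n\geq1$.
\end{prop}

\begin{proof}
If $\cF\neq0$ then $0\in\WF(\cF)$, so we may assume that $f\neq0$. Then $\psi$ is nontrivial on $J_n$. Let $J'$ be its kernel.

We must show that the functor $\cK\mapsto\e_{J_n}*(\cK\star\cF)$ vanishes on $\Dmod(\Fl)$. On each Schubert variety it is given by a holonomic kernel. So it is enough to take for $\cK$ the delta sheaf $\delta_g$ at a closed point.

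The complex $\mathcal G=(\e_{J'}*\delta_g)\star\cF$ is constructible, since $\psi$ is trivial on $J'$. It is $J'$-equivariant, so the moments of its singular support lie in $\bC f+\mathfrak j_n^\perp$. By Lemma \ref{l:conv}(1) they lie in $\WF(\cF)$. By Lemma \ref{l:scale}(1), they must then lie in $\mathfrak j_n^\perp$.

Hence $\mathcal G$ is locally constant along the fibers of the $\mathbb G_a$-torsor $J'\bs\cX\to J_n\bs\cX$ \cite[Proposition 5.4.5]{KS}, and so is pulled back from the base. Its average against the nontrivial character $\psi$ is zero. This average is $\e_{J_n}*(\delta_g\star\cF)$.
\end{proof}

\subsection{The Radon transform}

\sss Let $I^-\subset G(\bC[t^{-1}])$ be the preimage of the opposite Borel subgroup, and let $\cX_0=G_F/I^-$ be the thick flag scheme. It is the space $\cX$ for $\mathbb P^1$ with Iwahori level at $\infty$. Its $I$-orbits are indexed by $W$, and $w$ has codimension $\ell(w)$. Write $\Delta^w$ and $\IC^w$ for the standard and simple sheaves.

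Every $\IC^w$ has nilpotent singular support. Indeed, its moments lie in $\mathfrak i^+$, and are conjugate to elements of the annihilator of $\on{Lie}I^-$. So each homogeneous invariant polynomial of positive degree takes on them a value in $t\bC[\![t]\!]\cap t^{-1}\bC[t^{-1}]=0$.

Consider the equivariant functor
$$R:\Dmod(\Fl)\to\Dmod(\cX_0),\qquad R(\cK)=\cK\star\Delta^1 .$$
The following lemma is known; see \cite{Yu}. We recall the argument.

\begin{lemma}\label{l:radon}
The functor $R$ is fully faithful, and is an equivalence on $I^+$-invariants and on $I$-invariants. The sheaf $R(T_w)$ is a projective cover of $\IC^w$, and is $!$-extended from the union of the orbits $y\leq w$.
\end{lemma}

\begin{proof}
A calculation in rank one gives $R(\nabla_w)\simeq\Delta^w$. These objects compactly generate $\Dmod(I^+\bs\cX_0)$. The map $\Hom(\nabla_1,\nabla_w)\to\Hom(\Delta^1,\Delta^w)$ is an isomorphism, since both sides are $\bC$ for $w=1$ and vanish otherwise. As $R$ commutes with the invertible functors $\wh\nabla_y\star-$, it is an equivalence on $I^+$-invariants, and hence on $I$-invariants. The representation $\Dmod(\Fl)$ is Iwahori-generated, so $R$ is fully faithful by \cite[\S5.5]{CD}.

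The costandard filtration of $T_w$ gives a standard filtration of $R(T_w)$. Its terms are $\Delta^y$ with $y\leq w$, and it has $\Delta^w$ as a quotient. Finally, $\Hom(\Delta^1,-)$ is $t$-exact, because the orbit of $1$ is open. By (T1), so is $\Hom(R(T_w),-)$. Thus $R(T_w)$ is an indecomposable projective object which surjects onto $\IC^w$.
\end{proof}

\begin{lemma}\label{l:thick}
Let $Y'\subset\cN$ be closed and $\chG$-stable. Then $\sM_{Y'}\star\IC^w=0$ if and only if $O_w\not\subset Y'$.
\end{lemma}

\begin{proof}
By (T1) and Lemma \ref{l:radon},
$$\Hom(\Delta^1,T_{w^{-1}}\star\IC^w)\simeq\Hom(R(T_w),\IC^w)\neq0 .$$
If $O_w=O_{w^{-1}}$ lies in $Y'$, this gives $\sM_{Y'}\star\IC^w\neq0$.

Suppose that $O_w\not\subset Y'$. By Theorem \ref{t:tilt} and Lemma \ref{l:radon}, $\IC^w$ lies in the right orthogonal of $R(\sM_{Y'})$. This orthogonal is stable under the functors $\wh T_u\star-$, since $R(\sM_{Y'})$ is stable under their adjoints. So it contains $T_u\star\IC^w$ for every $u$.

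On the other hand, $\IC^w=R(\cK)$ for some $\cK\in\sH$. If $O_u\subset Y'$, then $T_u\star\IC^w\simeq R(T_u\star\cK)$ lies in $R(\sM_{Y'})$. Hence it is zero.
\end{proof}

\section{Whittaker models and Langlands parameters}\label{s:main}

We now prove the results of the introduction. As before, $Y=\ol{d(f)}$.

\begin{proof}[Proof of Theorem \ref{t:A}]
Proposition \ref{p:lower} gives $\sC_Y\subset\langle\Wh_f(\sC)\rangle$. For the other inclusion, by Lemma \ref{l:down} it suffices to show that $\sC^{J_n,\psi}\subset\sC_Y$ for every $n$.

Since $\sC$ is Iwahori-generated, $\sC^{J_n,\psi}$ is generated by the objects
$$(\e_{J_n}*\cA*\delta)\star c,$$
where $c\in\sC^I$ and $\cA$ is a compact object of $\Dmod(G_F/I^+)$. Consider the triangle $\delta_Y\to\delta\to\delta^Y$ in $\sM$, with $\delta_Y\in\sM_Y$ and $\delta^Y$ right orthogonal to $\sM_Y$. The objects $(\e_{J_n}*\cA*\delta_Y)\star c$ lie in $\sC_Y$. So it is enough to show that $\e_{J_n}*\cA*\delta^Y=0$. By Lemma \ref{l:radon}, this is equivalent to
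\begin{equation}\label{e:goal}
\e_{J_n}*\cA*R(\delta^Y)=0 .
\end{equation}

The complex $R(\delta^Y)$ is right orthogonal to the projectives $R(T_w)$ with $O_w\subset Y$. So on any open union of finitely many orbits, its cohomology sheaves have only constituents $\IC^w$ with $O_w\not\subset Y$.

Each such $\IC^w$ lies in $\cS$, by Lemma \ref{l:thick}. By Proposition \ref{p:nomoment}, its wave front set does not meet $f+\fp^+$. It has nilpotent singular support, so Proposition \ref{p:noaverage} gives $\e_{J_n}*\cA*\IC^w=0$.

Finally, the functor $\e_{J_n}*\cA*-$ is continuous and has bounded amplitude. Its kernel has quasi-compact support, so its value on a quasi-compact open subset depends only on the restriction of its argument to a quasi-compact open subset. This proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:B}]
By Theorem \ref{t:tilt}, for any closed $Y'$ the representation $\sC_{Y'}$ is generated by the $\sC_{\ol O}$ with $O\subset Y'$. So an orbit which is minimal among those with $\sC_{\ol O}\neq0$ belongs to $\SSu(\sC)$. Conversely, $\sC_{\ol O}\neq0$ for every $O\in\SSu(\sC)$. Thus $\sC_Y\neq0$ if and only if $Y$ contains an orbit of $\SSu(\sC)$. Now (1) follows from Theorem \ref{t:A}.

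For (2), write $[f]$ for the geometric orbit of $f$. We use two properties of Sommers' duality \cite{So,Ac}. First, $d(f)\leq d_{BV}([f])$. Second, every orbit $O\subset\cN$ equals $d(f)$ for some $f$ with $[f]=d_{BV}(O)$.

If $\Wh_f(\sC)\neq0$, then $d_{BV}([f])\geq d(f)\geq O$ for some $O\in\SSu(\sC)$. Therefore
$$[f]\leq d_{BV}(d_{BV}[f])\leq d_{BV}(O).$$
By the second property and (1), each orbit $d_{BV}(O)$ with $O\in\SSu(\sC)$ is attained. The image of $d_{BV}$ consists of special orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
The equivalence of (2) and (3) is Corollary \ref{c:B}. By Lemma \ref{l:scale}(2), condition (1) says that $\WF(\cF)$ meets $f+\fp^+$.

If it does not, then $\Wh_f\langle\cF\rangle=0$ by Proposition \ref{p:noaverage} and Lemma \ref{l:down}. Conversely, if $\Wh_f\langle\cF\rangle=0$, then $\sM_Y\star\cF=0$ by Proposition \ref{p:lower}. So $\WF(\cF)$ does not meet $f+\fp^+$, by Proposition \ref{p:nomoment}.
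\end{proof}

\begin{proof}[Proof of Corollary \ref{c:D}]
The set $\ol{\WF(\IC^w)}$ consists of nilpotent elements. By Theorems \ref{t:C} and \ref{t:A}, it contains $f$ if and only if $\langle\IC^w\rangle_Y\neq0$. The $I$-invariants of $\langle\IC^w\rangle$ are generated by $\sH\star\IC^w$, and $\sM_Y$ is stable under the right action of $\sH$. So this condition is equivalent to $\sM_Y\star\IC^w\neq0$. By Lemma \ref{l:thick}, it holds if and only if $O_w\leq d(f)$.
\end{proof}

\end{document}
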